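\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{\mathbb{H}^{n+1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\na}{\nabla}
\newcommand{\hna}{\widehat{\nabla}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[On a fractional conformal invariant]{On a fractional conformal invariant of asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an asymptotically hyperbolic manifold of dimension $n+1\geq 3$ and let $\Lambda_\gamma(X)$ be its fractional Yamabe invariant. If $X$ is spin, has scalar curvature at least $-n(n+1)$ and is not the hyperbolic space, we prove that for $0<\gamma<\frac12$:
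\[
\Lambda_\gamma(X)<\Lambda_\gamma(\HH).
\]
The fractional Yamabe problem then has a minimizing solution. This statement is false for every $\gamma\in(\frac12,1)$. We also prove the fractional positive mass conjecture for Poincar\'e--Einstein manifolds, for all $\gamma\in(0,1)$ and without spin assumption.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ov X$ be a compact connected manifold of dimension $n+1\geq3$, with interior $X$ and non-empty boundary $M$. Let $g_+$ be an asymptotically hyperbolic metric on $X$. Each metric $h_0$ of the conformal infinity determines near $M$ a defining function $y$ such that:
\[
\ov g:=y^2g_+=dy^2+h_y .
\]
We extend $y$ positively to $X$ and assume that $\ov g$ is smooth on $\ov X$. Scattering theory provides conformally covariant operators $P_\gamma$ of order $2\gamma$ on $M$ (see \cite{GZ} and \cite{CG}). The fractional Yamabe problem of Gonz\'alez and Qing \cite{GQ} asks for a metric $h_0$ for which $P_\gamma1$ is constant. For $0<\gamma<1$ we set:
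\[
\beta=\tfrac n2-\gamma,\qquad m=1-2\gamma,\qquad p=\tfrac n\beta,\qquad L=-\Delta_{g_+}-\beta(n-\beta).
\]
The usual assumptions of the theory are in force throughout: the bottom of the $L^2$-spectrum of $L$ is positive, and $M$ is minimal in $(\ov X,\ov g)$ if $\gamma\geq\frac12$. Up to a positive factor depending on $\gamma$, the invariant attached to the problem is (see \cite{GQ}, \cite{CC} and \cite{KMW}):
\[
\Lambda_\gamma(X):=\inf_U\frac{E(U)}{\|U\|^2_{L^p(M)}},\qquad E(U):=\int_Xy^m\big(|\na U|^2+V_yU^2\big)dv(\ov g),
\]
where $V_y=y^{-\beta-2}L(y^\beta)$. It is shown in \cite{GQ} that:
\begin{equation}\label{large}
\Lambda_\gamma(X)\leq\Lambda_\gamma(\HH),
\end{equation}
and that the problem has a minimizing solution when (\ref{large}) is strict.

For $\gamma=\frac12$ and constant scalar curvature, this is Escobar's boundary Yamabe problem \cite{Es}. For other orders, strictness was obtained from local conditions in \cite{GQ}, \cite{GW} and \cite{KMW}. In particular, under vanishing conditions on $R_{g_+}+n(n+1)$, Kim, Musso and Wei treat non-umbilic boundaries for $n\geq4$ and umbilic boundaries which are not locally conformally flat for $n>4+2\gamma$. When $g_+$ is Einstein and $M$ is locally conformally flat or $n=2$, they reduce strictness to the positivity of the constant term $A$ of a Green function. The assertion $A>0$ is the fractional positive mass conjecture. Mayer and Ndiaye established the expansion which defines $A$ in \cite{MN2}. In \cite{MN1} they bypassed the conjecture and found solutions, not necessarily minimizing, by a topological argument. For Einstein metrics whose conformal infinity has non-negative Yamabe type, strictness also follows from the volume comparison of Wang and Zhou \cite{WZ}.

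We consider the two following situations:
\begin{itemize}
\item[(S)] $0<\gamma<\frac12$, $\ov X$ is spin and $R_{g_+}\geq-n(n+1)$;
\item[(R)] $0<\gamma<1$ and $\mathrm{Ric}_{g_+}\geq-ng_+$.
\end{itemize}

\begin{theorem}\label{main}
Assume {\rm(S)} or {\rm(R)}. If $(X,g_+)$ is not isometric to $\HH$, then:
\[
\Lambda_\gamma(X)<\Lambda_\gamma(\HH).
\]
Hence the fractional Yamabe problem has a minimizing solution.
\end{theorem}

Call $q\in M$ a \emph{flat point} if $h_y=\delta+O(y^n)$ for some $h_0$ and some coordinates $x$ centered at $q$. By the Fefferman--Graham expansion, every point is flat when $g_+$ is Einstein and $M$ is locally conformally flat or $n=2$. If $\Lambda_\gamma(X)>0$ and $z=(x,y)$, the normalized Green function of $E$ at a flat point is $|z|^{-2\beta}+A+o(1)$. The next statement thus contains the conjecture.

\begin{theorem}\label{mass}
Assume {\rm(S)} or {\rm(R)}, and $\Lambda_\gamma(X)>0$. Then $A\geq0$ at each flat point, and $A=0$ only if $(X,g_+)$ is isometric to $\HH$.
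\end{theorem}

The bound $\frac12$ in (S) cannot be increased in either theorem.

\begin{theorem}\label{sharp}
Let $n\geq2$ and $\frac12<\gamma<1$. On the doubled anti-de Sitter--Schwarzschild manifold of sufficiently small positive mass, which is spin and has $R_{g_+}=-n(n+1)$, equality holds in (\ref{large}). Moreover the infimum is not attained and $A<0$.
\end{theorem}

Our starting point is the work of Raulot \cite{R1} on the chiral bag invariant. He carries the extremal spinor of the model space to a boundary point through Fermi coordinates, in a way which preserves the conformally covariant chiral bag condition. He then recovers a scalar inequality from Hijazi's inequality \cite{Hi}. The mass counterpart of this method is in \cite{R2}, after \cite{Wi} and \cite{AH}. We run this scheme in the non-integer dimension $n+1+m$, following the weighted viewpoint of Case and Chang \cite{CC}. The Lichnerowicz formula then has an extra term proportional to $m$, which has the right sign for $\gamma<\frac12$.

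Under (S) the proof has four steps. Section~\ref{cb} introduces the weighted Dirac operator. Sections~\ref{vc} and~\ref{hyp} characterize $A$ and describe the model, including a positive Lagrange multiplier for the scalar curvature. In Section~\ref{pole} we construct a harmonic spinor with a pole on $M$. The test functions are estimated in Section~\ref{est}. Case (R) is treated in Section~\ref{ric} by comparison geometry, and Theorem~\ref{sharp} is proved in Section~\ref{ex}. The spin structure is needed only in alternative (b) of Lemma~\ref{alt}; we do not treat that alternative for non-spin manifolds under the scalar curvature bound alone.

\section{Chiral bag boundary condition with a weight}\label{cb}

For a positive function $\rho$ on $X$, put $g=\rho^2g_+$, $d\mu=\rho^mdv(g)$ and $\Delta_\mu=\rho^{-m}\dv(\rho^m\na\,\cdot)$. We also set:
\[
\cS=R_{g_+}+n(n+1),\qquad a=\frac{2\beta}{2\beta+1}=1-\frac1{n+m}.
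\]
The conformal change formulas give $\rho^{-\beta-2}L(\rho^\beta U)=-\Delta_\mu U+V_\rho U$ and:
\begin{equation}\label{VS}
\begin{aligned}
V_\rho&=-\beta\rho^{-1}\Delta\rho-\beta(n-\beta)\rho^{-2}(1-|\na\rho|^2),\\
\rho^{-2}\cS&=R_g+2n\rho^{-1}\Delta\rho+n(n+1)\rho^{-2}(1-|\na\rho|^2).
\end{aligned}
\end{equation}
The weighted scalar curvature is:
\[
R_\rho:=\tfrac4aV_\rho+\rho^{-2}\cS=R_g-2m\rho^{-1}\Delta\rho+m(m-1)\rho^{-2}(1-|\na\rho|^2).
\]
Thus $-\Delta_\mu+\frac a4R_\rho=\rho^{-\beta-2}(L+\frac a4\cS)\rho^\beta$ is covariant under changes of $\rho$.

Assume now (S). Let $\Sigma$ be the spinor bundle if $n+1$ is even. Otherwise let it be the sum of two copies of that bundle with opposite Clifford multiplications. The complex volume element, respectively the exchange of the copies, is a chirality operator $\Gamma$: a parallel unitary involution which anticommutes with Clifford multiplication. If $D$ is the Dirac operator of $g$, we define:
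\[
\K\psi=\frac1{2\rho}(\na\rho\cdot\psi+\Gamma\psi),\qquad\D=D+m\K,\qquad\hna\psi=(\na\psi,\sqrt m\,\K\psi).
\]
Related operators with a weight or a potential appear in \cite{BO} and \cite{CZ}. When $\rho$ is a defining function, $\na\rho$ is the inner unit normal $\nu$ along $M$. For a smooth spinor $\psi$, the spinor $\K\psi$ is then bounded exactly when $\psi$ satisfies the chiral bag condition $\nu\cdot\Gamma\psi=\psi$ on $M$.

\begin{proposition}\label{dirac}
We have:
\begin{equation}\label{lich}
\D^2=\na^*\na-m\na_{\na\log\rho}+m\K^*\K+\tfrac14R_\rho .
\end{equation}
The operator associated with $e^f\rho$ is $e^{-(n+m+2)f/2}\,\D\,e^{(n+m)f/2}$. Finally, if $\D\psi=0$, then almost everywhere:
\begin{equation}\label{kato}
|\hna\psi|^2\geq(2-a)\big|\na|\psi|\big|^2 .
\end{equation}
\end{proposition}

\begin{proof}
With $Z=\na\log\rho$ we compute $\K^2=\frac14(\rho^{-2}-|Z|^2)$ and:
\[
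D\K+\K D=-\na_Z-\tfrac12\dv Z-\tfrac1{2\rho}Z\cdot\Gamma,\qquad
\K^*\K=\tfrac14(|Z|^2+\rho^{-2})-\tfrac1{2\rho}Z\cdot\Gamma .
\]
Together with $D^2=\na^*\na+\frac14R_g$, this gives (\ref{lich}). Under the change of $\rho$, the operators $D$ and $\K$ become $e^{-f}(D+\frac n2\na f\cdot)$ and $e^{-f}(\K+\frac12\na f\cdot)$, whence the covariance. If $\D\psi=0$, choose an orthonormal frame with $e_0$ parallel to $\na|\psi|$. Since $m>0$:
\[
\big|\na|\psi|\big|^2\leq|\na_{e_0}\psi|^2\leq(n+m)\Big(\sum_{i=1}^n|\na_{e_i}\psi|^2+m|\K\psi|^2\Big),
\]
and (\ref{kato}) follows.
\end{proof}

Let $\rho$ be a defining function and let $\psi,\xi$ be smooth spinors satisfying the chiral bag condition, one of them with compact support. The weight $\rho^m$ kills the boundary terms, so (\ref{lich}) yields:
\begin{equation}\label{ilich}
\int\langle\D\psi,\D\xi\rangle d\mu=\int\Big(\langle\hna\psi,\hna\xi\rangle+\tfrac14R_\rho\langle\psi,\xi\rangle\Big)d\mu .
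\end{equation}

\section{Variational characterization of the mass}\label{vc}

Here $0<\gamma<1$ and $\Lambda_\gamma(X)>0$. Let $H^1$ be the Sobolev space of $\ov X$ with weight $y^m$. We have $V_y=O(1/y)$, and $V_y$ is bounded if $\gamma\geq\frac12$, so the potential term of $E$ is compact on $H^1$. The form $E$ is positive on functions with non-zero trace. By the spectral assumption, it is also positive on non-zero functions with zero trace. Hence it is coercive.

Given $q\in M$ and coordinates $z=(x,y)$ centered at $q$, fix a smooth positive function $G_0$ on $Y:=\ov X\setminus\{q\}$ with $G_0=|z|^{-2\beta}$ near $q$ and $\pa_yG_0=0$ on $M$. We write $\chi_s=\chi(|z|/s)$, where $\chi$ is a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Suppose that $q$ is flat and put $F=y^{-\beta-2}L(y^\beta G_0)$. Since $\dv(y^m\na|z|^{-2\beta})=0$ for the Euclidean metric, $F=O(|z|^{2\gamma-2})$ near $q$. By Hardy's inequality, the functional:
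\[
\cJ(\zeta)=\int y^mF(G_0+2\zeta)\,dv(\ov g)+E(\zeta)
\]
is continuous on $H^1$. It has a unique minimizer $\zeta_0$, and the Green function is $G_0+\zeta_0$. The function $\zeta_0$ is continuous at $q$ by the regularity theory for $A_2$ weights (see \cite{FKS}, and \cite{MN2} for a full expansion in the Einstein case), and $A=\zeta_0(q)$. The following is the analogue of a result of Hermann and Humbert \cite{HH}.

\begin{proposition}\label{var}
With $c_0=2\beta\int_{\mathbb S^n_+}y^m$, we have $c_0A=-\min\cJ$.
\end{proposition}

\begin{proof}
Let $\zeta\in H^1_{\rm loc}(Y)$ have a limit at $q$. Moving all derivatives onto $(1-\chi_s)G_0$, we get:
\begin{equation}\label{green}
\lim_{s\to0}E\big(\zeta,(1-\chi_s)G_0\big)=\int y^mF\zeta+c_0\zeta(q),
\end{equation}
because $c_0$ is the flux of $-y^m\na|z|^{-2\beta}$. For $\zeta=\zeta_0$ the left-hand side is $-\int y^mFG_0$. Thus $c_0A=-\int y^mF(G_0+\zeta_0)=-\cJ(\zeta_0)$.
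\end{proof}

\section{The case of the hyperbolic space}\label{hyp}

Consider the upper half-space with $g_{\mathbb H}=y^{-2}|dz|^2$. By \cite{Li} and \cite{CS}, $\Lambda_\gamma(\HH)$ is attained by the bounded solution $U$ of $\dv(y^m\na U)=0$ with $U(x,0)=(1+|x|^2)^{-\beta}$. The function $u=y^\beta U$ is the positive solution of $Lu=0$ which is radial about $(0,1)$, and it decreases with the distance. So $u=f(\vartheta)$, where $\vartheta=(1+|z|^2)/y$ is twice the hyperbolic cosine of this distance. The differential equation for $f$ gives the following expansion, which can be differentiated:
\begin{equation}\label{f}
f(\vartheta)=\vartheta^{-\beta}\Big(1-\frac\sigma{2\gamma}\vartheta^{-2\gamma}+O(\vartheta^{-2})\Big).
\end{equation}
Thus $-y^m\pa_yU=\sigma U^{p-1}$ at $y=0$. If $P_0=\int_{\mathbb R^n}U^p$, then $E(U)=\sigma P_0$ and $\Lambda_\gamma(\HH)=\sigma P_0^{1-2/p}$.

We will recognize $\HH$ in the following way.

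\begin{lemma}\label{rigid}
If a smooth function $b$ on $(X,g_+)$ satisfies $|\na b|=1$ and $\na^2b=db\otimes db-g_+$, then $X$ is isometric to $\HH$.
\end{lemma}

\begin{proof}
The flow of $\na b$ gives $X=\mathbb R\times N$ with $g_+=db^2+e^{-2b}g_N$ and $g_N$ complete. As $g_+$ has bounded curvature, $g_N$ is flat. As its injectivity radius is bounded below, $N$ has no closed geodesic. So $N=\mathbb R^n$.
\end{proof}

In the rest of this section $\gamma<\frac12$. We introduce the multiplier:
\[
\lambda=\int_\vartheta^\infty(s-\vartheta)f'(s)^2ds>0,\qquad\Theta=y^{-2\beta}\lambda .
\]
From (\ref{f}) we obtain:
\begin{equation}\label{theta}
\Theta=(1+|z|^2)^{-2\beta}\Big(\frac a4-\frac{\sigma\beta(n-\beta)}{\gamma n(n+1)}\vartheta^{-2\gamma}+O(\vartheta^{-4\gamma})\Big).
\end{equation}
For functions $\tilde U,\tilde\Theta$ on $\ov X$, put $P=\int_M|\tilde U|^p$ and:
\[
\Phi(\tilde U,\tilde\Theta)=E(\tilde U)+\int y^{m-2}\tilde\Theta\,\cS\,dv(\ov g)-\frac{2\sigma}pP .
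\]
The model value is $\Phi_0=(1-\frac2p)\sigma P_0$. Taylor's formula for $P^{2/p}$ gives:
\begin{equation}\label{crit}
E(\tilde U)-\Lambda_\gamma(\HH)P^{2/p}=\Phi-\Phi_0-\int y^{m-2}\tilde\Theta\,\cS+O\big((P-P_0)^2\big).
\end{equation}
We write $\Phi(h;\cdot,\cdot)$ for the same functional on the half-space with $h_y=\exp h$, where $h(z)$ is a symmetric $n\times n$ matrix.

\begin{proposition}\label{first}
The derivative of $\Phi(\,\cdot\,;U,\Theta)$ at $0$ vanishes on every smooth $h$ with compact support in the closed half-space.
\end{proposition}

\begin{proof}
On $\HH$ we have $\na^2\vartheta=\vartheta g_{\mathbb H}$, so $\na^2\lambda-du\otimes du$ is a multiple of $g_{\mathbb H}$. The tensors:
\[
\na^2\lambda-(\Delta\lambda)g_{\mathbb H}+n\lambda g_{\mathbb H}\quad\text{and}\quad du\otimes du-\tfrac12\big(|du|^2-\beta(n-\beta)u^2\big)g_{\mathbb H}
\]
are divergence-free, differ by a multiple of $g_{\mathbb H}$ and tend to zero at infinity. They are therefore equal. This proves the claim when $h$ is supported in $\{y>0\}$. In general, by (\ref{VS}), the derivative is:
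\begin{multline}\label{lin}
\int y^m\Big[\tfrac12\tr h\,|\na U|^2-h(\na U,\na U)+\big(n\Theta-\tfrac\beta2U^2\big)\frac{\pa_y\tr h}y\\
+\Theta(\pa_i\pa_jh_{ij}-\Delta\tr h)\Big]dz-\frac\sigma p\int_{\mathbb R^n}U^p\tr h .
\end{multline}
Integrate by parts on $\{y>s\}$. The interior term vanishes by the first case. There remains:
\[
\int_{y=s}\Big[y^m\Theta\,\pa_y\tr h-y^{-2\gamma}\big((n+m)\Theta+y\pa_y\Theta-\tfrac\beta2U^2\big)\tr h\Big].
\]
The first term tends to $0$. In the second, the singular part cancels since $(n+m)\frac a4=\frac\beta2$. By (\ref{f}) and (\ref{theta}), the coefficient of $\tr h$ tends to $\frac{\sigma\beta}\gamma\big(\frac{n-\beta}n-\frac12\big)U^p=\frac\sigma pU^p$. This cancels the last term of (\ref{lin}).
\end{proof}

By scaling, the same holds for $U_\ep=\ep^{-\beta}U(z/\ep)$ and $\Theta_\ep=\ep^{-2\beta}\Theta(z/\ep)$. These functions satisfy:
\begin{equation}\label{bounds}
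U_\ep^2+\Theta_\ep\leq C\ep^{2\beta}(\ep+|z|)^{-4\beta},\qquad|\na U_\ep|\leq C\ep^\beta y^{-m}(\ep+|z|)^{-n}.
\end{equation}
Suppose that $h$ is bounded and $|\pa^jh|\leq C|z|^{k-j}$ for $j\leq2$. Then the interior and boundary integrands of $\Phi(h;U_\ep,\Theta_\ep)$ differ from their first order expansions in $h$ by at most:
\begin{equation}\label{rem}
C|z|^{2k}y^m\Big(|\na U_\ep|^2+\frac{U_\ep^2+\Theta_\ep}{y|z|}\Big)\quad\text{and}\quad C|x|^{2k}U_\ep^p .
\end{equation}
Since $0<m<1$, the integrals of (\ref{rem}) over $\{s\leq|z|\leq2s\}$ are $O(\ep^{2\beta}s^{2k-2\beta})$.

\section{A harmonic spinor with a pole on the boundary}\label{pole}

In this section we assume (S) and $\Lambda_\gamma(X)>0$. We also assume that near $q$ we have $h_y=\exp h$ with $h=O(|z|^k)$, for an integer $k\geq\frac n2$. In particular $k>\beta$.

On $Y$ we take $\rho=G_0^{1/\beta}y$ and $r=G_0^{1/(2\beta)}$. In the coordinates $z/|z|^2$, the metric $g=\rho^2g_+$ is asymptotic to a Euclidean half-space, $\rho$ is the last coordinate and $r$ is the radius. By covariance, $|R_\rho|\leq C\rho^{-1}r^{-k-1}$.

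Let $\cH$ be the completion of $C_c^\infty(Y)$ for the norm $\|\na\phi\|_{L^2(\mu)}$. No condition is imposed on $M$. The radial Hardy inequality in dimension $n+1+m$, together with the Poincar\'e inequality on a compact part, controls $\int r^{-2}\phi^2d\mu$. One integration by parts in $\rho$ on dyadic half-annuli then gives, since $m>0$:
\[
\int\frac{\phi^2}{r\rho}\,d\mu\leq C\int\Big(\frac{|\phi||\na\phi|}r+\frac{\phi^2}{r^2}\Big)d\mu\leq C\|\phi\|_\cH^2 .
\]
Hence $\int R_\rho\phi^2d\mu$ is a compact form on $\cH$. As $k>\beta$, we also have $\int|R_\rho\phi|d\mu\leq C\|\phi\|_\cH$. Moreover $\cS\geq0$ and the coercivity of $E$ give:
\begin{equation}\label{pos}
\int\big(|\na\phi|^2+\tfrac a4R_\rho\phi^2\big)d\mu\geq c\int y^mG_0^2\phi^2dv(\ov g),\qquad c>0 .
\end{equation}

Let $\cH^\Gamma$ be the completion, for $\|\hna\xi\|_{L^2(\mu)}$, of the smooth compactly supported spinors satisfying the chiral bag condition. It consists of all $\xi$ with $\hna\xi$ and $\xi/r$ in $L^2(\mu)$. Indeed, after cutting off at infinity, write $\xi^\pm=\frac12(1\pm\nu\cdot\Gamma)\xi$ near $M$, with $\nu$ the unit vector along $\pa_y$. Locally $|\K\xi|=|\xi^-|/\rho+O(|\xi|)$, so $\xi^-$ can be cut off near $M$, and both components can then be smoothed.

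We now transplant the model spinor as in \cite{R1}. Trivialize $\Sigma$ near $q$ by the $\ov g$-orthonormal frame $(e^{-h/2}\pa_1,\dots,e^{-h/2}\pa_n,\pa_y)$. In this frame $\Gamma$ and $\nu\cdot$ are constant matrices. Take a constant unit spinor $\varphi_0$ with $\nu\cdot\Gamma\varphi_0=\varphi_0$. Let $\psi_0$ be $\frac z{|z|}\cdot\varphi_0$ multiplied by a fixed cut-off function equal to $1$ near $q$. It satisfies the chiral bag condition, because tangential vectors commute with $\nu\cdot\Gamma$. When $h=0$, it is the inversion of a constant spinor near $q$, and $\hna\psi_0=0$ there. In general $|\hna\psi_0|\leq Cr^{-k-1}$; for the term $\K\psi_0$, this uses that $\pa_{x_i}\rho$ carries a factor $y$. So $\hna\psi_0\in L^2(\mu)$.

An index $s$ will refer to the metric obtained by replacing $h$ with $(1-\chi_s)h$.

\begin{lemma}\label{witten}
The limit $\alpha=\lim_{s\to0}\int R_{\rho,s}\,d\mu_s$ exists. For $e\in\{0,1\}$ and $\psi\in e\psi_0+\cH^\Gamma$:
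\begin{equation}\label{wit}
\int|\D\psi|^2d\mu=\int|\hna\psi|^2d\mu+\frac14\Big(e\alpha+\int R_\rho(|\psi|^2-e)\,d\mu\Big).
\end{equation}
\end{lemma}

\begin{proof}
For the modified metric, $\hna\psi_0$ and $R_{\rho,s}$ vanish near $q$. So (\ref{ilich}) holds with $\psi=\xi=\psi_0$. The bound on $\hna\psi_0$ is uniform in $s$. Dominated convergence gives the existence of $\alpha$, and (\ref{wit}) for $\psi_0$. The general case follows from (\ref{ilich}), which extends by continuity to $\psi\in e\psi_0+\cH^\Gamma$ and $\xi\in\cH^\Gamma$.
\end{proof}

\begin{lemma}\label{hij}
Let $\psi\in e\psi_0+\cH^\Gamma$ satisfy $\D\psi=0$ and put $v=|\psi|^a$. Then $v-e\in\cH$ and:
\[
\int|\na v|^2d\mu+\frac a4\Big(e\alpha+\int R_\rho(v^2-e)\,d\mu\Big)\leq0 .
\]
\end{lemma}

\begin{proof}
Let $t=|\psi|$ and $t_\ep=\max(t,\ep)$, with $\ep<\frac12$. The spinor $\xi=(t_\ep^{2a-2}-1)\psi$ belongs to $\cH^\Gamma$, since $|\xi|\leq C_\ep|t-e|$ and $|\hna\xi|\leq C_\ep|\hna\psi|$. Add the real part of (\ref{ilich}) to (\ref{wit}):
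\begin{multline*}
0=\int t_\ep^{2a-2}|\hna\psi|^2d\mu+(2a-2)\int_{t>\ep}t^{2a-2}|\na t|^2d\mu\\
+\frac14\Big(e\alpha+\int R_\rho(t_\ep^{2a-2}t^2-e)\,d\mu\Big).
\end{multline*}
By (\ref{kato}), the sum of the first two integrals is at least $\frac1a\int|\na t_\ep^a|^2d\mu$. Since $1<2a<2$, we have $|t_\ep^{2a-2}t^2-e|\leq C(|t-e|+|t-e|^2)$ uniformly in $\ep$. So the last integral converges as $\ep\to0$. The functions $t_\ep^a-\max(e,\ep)^a$ are then bounded in $\cH$, and we conclude by weak lower semicontinuity.
\end{proof}

\begin{lemma}\label{iso}
The operator $\D:\cH^\Gamma\to L^2(\mu)$ is an isomorphism.
\end{lemma}

\begin{proof}
It is injective by Lemma~\ref{hij} with $e=0$ and by (\ref{pos}). As the curvature term in (\ref{wit}) is compact, it follows that:
\begin{equation}\label{coer}
\|\xi\|_{\cH^\Gamma}\leq C\|\D\xi\|_{L^2(\mu)} .
\end{equation}
Let $\varphi\in L^2(\mu)$ be orthogonal to the image. It is smooth and harmonic on $X$. We claim that $\eta\varphi\in\cH^\Gamma$ for all $\eta\in C_c^\infty(Y)$.

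We may assume that $\eta$ is supported in a boundary chart. By covariance we may also compute with $\rho=y$. Then $\D\xi=\nu\cdot(\pa_y\xi+\frac my\xi^-+\mathcal A\xi)$, where $\mathcal A$ has smooth coefficients and differentiates only in $x$. Let $\varphi_j$ be mollifications of $\eta\varphi$ in $x$. By Friedrichs' lemma, $\D\varphi_j\to\na\eta\cdot\varphi$ in $L^2(y^m)$. In particular $f_j=\pa_y\varphi_j+\frac my\varphi_j^-$ lies in $L^2(y^m)$, and:
\[
y^m\varphi_j^-=c_j(x)+\int_0^ys^mf_j^-\,ds .
\]
Testing the weak equation with spinors $\xi=\xi^+$, whose boundary values are free, gives $c_j=0$. Hardy's inequality then shows that $\varphi_j^-/y\in L^2(y^m)$. So $\varphi_j\in\cH^\Gamma$, and the claim follows from (\ref{coer}).

Finally take $\eta=1-\chi_s$. Since $\sup|\na\eta|_g\to0$ as $s\to0$, (\ref{coer}) gives $\varphi=0$.
\end{proof}

\begin{proposition}\label{neg}
For $\phi\in\cH$ put:
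\[
\cE(\phi)=\frac a4\alpha+\int\Big(|\na\phi|^2+\frac a4R_\rho(2\phi+\phi^2)\Big)d\mu .
\]
If $X$ is not isometric to $\HH$, there is $\phi\in C_c^\infty(Y)$ with $\cE(\phi)<0$.
\end{proposition}

\begin{proof}
Otherwise $\cE\geq0$ on $\cH$. Lemma~\ref{iso} provides a harmonic spinor $\psi\in\psi_0+\cH^\Gamma$. With $v=|\psi|^a$, Lemma~\ref{hij} shows that $v-1$ minimizes $\cE$. Hence $-\Delta_\mu v+\frac a4R_\rho v=0$, and $v$ is smooth and positive on $X$.

Take $\tilde\rho=v^{1/\beta}\rho$. By covariance $R_{\tilde\rho}=0$, and $\tilde\psi=\psi/|\psi|$ is harmonic for the corresponding operator. Since $|\tilde\psi|=1$, the scalar product of (\ref{lich}) with $\tilde\psi$ gives $\hna\tilde\psi=0$ pointwise. So in the metric $\tilde\rho^2g_+$, the spinor $\tilde\psi$ is parallel and $\na\tilde\rho\cdot\tilde\psi=-\Gamma\tilde\psi$. Therefore $\na\tilde\rho$ is a parallel unit vector field. Lemma~\ref{rigid} applies to $b=\log\tilde\rho$.
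\end{proof}

\begin{proof}[Proof of Theorem~\ref{mass} under {\rm(S)}]
At a flat point we can take $k=n$. Then $\rho^{-1}r^{-k-1}$ is $\mu$-integrable and $\alpha=\int R_\rho d\mu$. By covariance, for $\phi\in C_c^\infty(Y)$:
\[
\cE(\phi)=\cJ(G_0\phi)+\frac a4\int y^{m-2}\cS\,G_0^2(1+\phi)^2\geq\cJ(G_0\phi).
\]
We conclude with Propositions~\ref{var} and~\ref{neg}.
\end{proof}

\section{Orders $\gamma<\frac12$}\label{est}

In this section we prove Theorem~\ref{main} under (S). We may assume that $\Lambda_\gamma(X)>0$. Note that an integer $k$ satisfies $k<\beta$ if $k<\frac n2$, and $k>\beta$ otherwise.

\subsection{Expansion of the metric}

\begin{lemma}\label{alt}
We can choose $h_0$, a point $q$ and coordinates so that $h_y=\exp h$ satisfies one of the following.
\begin{itemize}
\item[(a)] $h=H+O(|z|^{k+1})$ with $1\leq k<\frac n2$ and $H=y^kT+H'\neq0$. Here $T$ is a constant symmetric matrix. Either $H'=0$, or $k=2$ and $H'_{ij}=-\frac13W_{ikjl}x_kx_l$, where $W$ is the Weyl tensor of $h_0$ at $q$.
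\item[(b)] $h=O(|z|^k)$ with $k=\lceil\frac n2\rceil$.
\end{itemize}
\end{lemma}

\begin{proof}
Use normal coordinates for $h_0$. If $n=2$, then (b) holds. Let $n\geq3$. If $\pa_yh_y\neq0$ at some point of $M$, then (a) holds with $k=1$. Otherwise $\pa_yh_y=0$ on $M$ for every choice of $h_0$, and (b) holds if $n\leq4$.

Let $n\geq5$. If $W\neq0$ at some point $q$, choose $h_0$ with vanishing Ricci tensor at $q$; this gives (a) with $k=2$. If $W\equiv0$, choose $h_0$ flat on an open set. On this set, either $h_y-\delta=O(y^{\lceil n/2\rceil})$, or its first Taylor coefficient in $y$ which is not identically zero has order $k<\frac n2$. In the latter case we take for $q$ a point where this coefficient is non-zero.
\end{proof}

\subsection{The local estimate}

Assume (a). Fix a small $s>0$ and a function $w\in C_c^\infty(\ov{\mathbb R^{n+1}_+})$ with $\int_{\mathbb R^n}U^{p-1}w=0$. We use the test pair:
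\[
\tilde U=\chi_sU_\ep+\ep^{k-\beta}w(z/\ep),\qquad\tilde\Theta=\chi_s\Theta_\ep .
\]
Corrections of this type, and the Fourier computations below, go back to \cite{Ma} and \cite{KMW}. Since $\tr H=0$ at $y=0$, we have $P-P_0=o(\ep^k)$.

Extend $h$ from $\{|z|\leq2s\}$ to a compactly supported field on the half-space. By (\ref{bounds}) and scaling:
\[
\Phi(\tilde U,\tilde\Theta)=\Phi\big(h(\ep\,\cdot);U+\ep^kw,\Theta\big)+O(\ep^{2\beta}).
\]
The terms linear in $h$ or in $w$ vanish, by Proposition~\ref{first} and the equation of $U$. As $k<\beta$, the functions (\ref{rem}) with $\ep=1$ are integrable. Dominated convergence gives:
\begin{equation}\label{second}
\Phi(\tilde U,\tilde\Theta)=\Phi_0+\ep^{2k}\big(Q(w)+o(1)\big),
\end{equation}
where $Q(w)$ is the integral of the terms of order $t^2$ in $\Phi(tH;U+tw,\Theta)$.

The tensor $H'$ is trace-free and divergence-free, and $H'x=0$. By (\ref{VS}), $\ep^{-k}\cS(\ep z)\to k(n+1-k)y^k\tr T$. So $\tr T\geq0$. If $\tr T>0$, Fatou's lemma gives $\int y^{m-2}\tilde\Theta\cS\geq c\ep^k$ with $c>0$, and (\ref{crit}) is negative for small $\ep$.

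Suppose now that $\tr T=0$. The scalar curvature of $dy^2+\exp(tH)$ is then $-\frac{t^2}4|\pa H|^2+O(t^3)$ (see \cite{Br}). Since $U$ is radial in $x$:
\begin{multline*}
Q(w)=\int y^m\Big(\tfrac12y^{2k}|T\na_xU|^2-\tfrac14\Theta\big(k^2y^{2k-2}|T|^2+|\pa H'|^2\big)\Big)\\
-2\int y^{m+k}T(\na U,\na w)+\cQ(w),
\end{multline*}
where $\cQ(w)=\int y^m|\na w|^2-(p-1)\sigma\int_{\mathbb R^n}U^{p-2}w^2$. In view of (\ref{crit}) and (\ref{second}), the next proposition settles case (a).

\begin{proposition}
The function $w$ can be chosen so that $Q(w)<0$.
\end{proposition}

\begin{proof}
If $T=0$, take $w=0$. Let $T\neq0$. By density, we may use any $w$ of finite energy whose trace is in $L^p$ and orthogonal to $U^{p-1}$.

The Fourier transform of $U$ in $x$ is $\widehat U=Cy^\gamma K_\gamma(|\xi|)K_\gamma(|\xi|y)$, where $K_\gamma$ is the modified Bessel function. If $\mathbf\Gamma$ denotes Euler's function, then for $j>2\gamma$:
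\[
I_j:=\int_0^\infty s^{j-1}K_\gamma^2\,ds=\frac{\sqrt\pi\,\mathbf\Gamma(\frac j2)\mathbf\Gamma(\frac j2+\gamma)\mathbf\Gamma(\frac j2-\gamma)}{4\mathbf\Gamma(\frac{j+1}2)},\qquad\frac{I_{j+2}}{I_j}=\frac{j(j^2-4\gamma^2)}{4(j+1)} .
\]
Put $B=\int y^{m+2k-2}U^2$, which is a constant times $I_{2k}I_{n-2k}$. By Plancherel's formula:
\[
\int y^{m+2k}|\na_xU|^2=k^2\theta B,\qquad\theta:=\frac{I_{2k+2}}{k^2I_{2k}}=\frac{2(k^2-\gamma^2)}{k(2k+1)} .
\]
An integration by parts gives $\int y^{m+2k}|\na U|^2=2k(k-\gamma)B$. Since $k<\beta$, a cut-off argument shows that (\ref{lin}) also vanishes for $h=y^{2k}\mathrm{Id}$. This yields:
\[
\int y^{m+2k-2}\Theta=\frac{n(n-2k)+2k\theta}{4n(n+1-2k)}\,B .
\]
Define $\cG(w)$ by $2\int y^{m+k}T(\na U,\na w)-\cQ(w)=\frac{2k^2|T|^2B}{n(n+2)}\cG(w)$. Discarding $H'$, we get $Q(w)\leq-k^2|T|^2B\,\mathcal F$ with:
\[
\mathcal F=\frac{n(n-2k)+2k\theta}{16n(n+1-2k)}-\frac\theta{2n}+\frac{2\,\cG(w)}{n(n+2)} .
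\]
Let $\tau=T(\xi,\xi)/|\xi|^2$, so that $\tau^2$ has spherical mean $\frac{2|T|^2}{n(n+2)}$. For $j\geq1$ define $\widehat w_j=\tau|\xi|^{j-k}y^j\widehat U$. These functions have zero trace. Using the equation of $\widehat U$ in the variable $y$, we find:
\begin{equation}\label{gram}
\cG\Big(\sum_jt_jw_j\Big)=\frac1{k^2I_{2k}}\Big(2\sum_jt_jI_{k+j+2}-\sum_{i,j}ij\,t_it_jI_{i+j}\Big).
\end{equation}

\emph{The case $n\geq4$.} Take $w=\theta w_k$, so that $\cG(w)=\theta^2$. Since $\gamma<\frac12$, we have $2k\theta>2k-1$, and the first term of $\mathcal F$ exceeds $\frac{n-1}{16n}$. The two other terms add up to at least $-\frac{n+2}{32n}$. Hence $\mathcal F>\frac{n-4}{32n}\geq0$.

\emph{The case $n=3$.} Here $k=1$ and $\theta=\frac12+d$, with $d=\frac16(1-4\gamma^2)>0$. We need:
\begin{equation}\label{need}
\cG(w)>\tfrac5{16}+\tfrac{35}{32}d .
\end{equation}
Let $\kappa=I_3/I_2$. The maximum of (\ref{gram}) on the span of $w_1,w_2$ is:
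\[
\theta^2+\frac{\kappa^2}{4(\theta-\kappa^2)}\Big(\frac12-\frac78d\Big)^2 .
\]
The function $\ell(t)=\log\frac{\mathbf\Gamma(t+1/2)^2}{\mathbf\Gamma(t)\mathbf\Gamma(t+1)}$ is concave, because $(\log\mathbf\Gamma)''$ is convex. So $\kappa^2/\theta=Ce^{\ell(1+\gamma)+\ell(1-\gamma)}$ decreases with $\gamma$. It equals $\frac12$ at $\gamma=\frac12$. The maximum is thus at least $\frac5{16}+\frac{25}{32}d+d^2$.

We add a third direction. Let $Z=Tx\cdot\na_x$ and $U_0=U(\cdot,0)$. Let $w_0$ be the bounded solution of $\dv(y^m\na w_0)=0$ with trace $ZU_0$. It is $\cQ$-orthogonal to $w_1$ and $w_2$. We have $\widehat w_0=\tau N(|\xi|)\widehat U$, where:
\[
N(s)=\gamma-\frac{sK_\gamma'(s)}{K_\gamma(s)},\qquad\int_0^\infty s^{j-1}NK_\gamma^2\,ds=\Big(\gamma+\frac j2\Big)I_j .
\]
Let $\mathcal P$ be the weighted Dirichlet-to-Neumann operator. Its symbol is a multiple of $|\xi|^{2\gamma}$. Applying $Z$ to $\mathcal PU_0=\sigma U_0^{p-1}$ shows that $(\mathcal P-(p-1)\sigma U_0^{p-2})ZU_0$ has Fourier transform $2\gamma\tau\,\widehat{\mathcal PU_0}$. Moreover $\omega=s^\gamma K_\gamma$ satisfies $\int_0^\infty s^m(\omega'^2+\omega^2)ds=I_2/\gamma$, by stationarity under dilations. Therefore:
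\[
\cG(tw_0)=\frac{I_3}{I_1}\big(2(1+\gamma)t-(3+2\gamma)t^2\big),\qquad\frac{I_3}{I_1}=\frac34d .
\]
The maximum in $t$ is at least $\frac14(1+\gamma)d$. Adding the two maxima, the left-hand side of (\ref{need}) exceeds the right-hand side by at least:
\[
d\Big(\frac5{48}+\frac\gamma4-\frac23\gamma^2\Big),
\]
which is positive for $0<\gamma<\frac12$.
\end{proof}

\subsection{The global estimate}

Assume (b). Take $\phi$ from Proposition~\ref{neg} and put $G=G_0(1+\phi)$. Fix $s_0$ such that $G=|z|^{-2\beta}$ for $|z|\leq2s_0$. We use the test pair:
\[
\tilde U=\chi_{s_0}U_\ep+(1-\chi_{s_0})\ep^\beta G,\qquad\tilde\Theta=\chi_{s_0}\Theta_\ep+(1-\chi_{s_0})\tfrac a4\ep^{2\beta}G^2\geq0 .
\]
Since $k<n$, we have $P-P_0=O(\ep^k)$, and so $(P-P_0)^2=o(\ep^{2\beta})$.

For $2s<s_0$, let $\Phi_s$ be the functional of the modified metric of Section~\ref{pole}. The part of $\Phi-\Phi_s$ which is linear in $h$ is the derivative in the direction $\chi_sh$. It vanishes by Proposition~\ref{first}. By (\ref{rem}):
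\[
|\Phi-\Phi_s|\leq C\ep^{2\beta}s^{2k-2\beta},
\]
with $C$ independent of $s$ and $\ep$.

On $\{|z|\leq s\}$ the integrands of $\Phi_s$ and $\Phi_0$ agree. Outside this set, the boundary integrals are $O(\ep^n)$. There we also have $\ep^{-\beta}U_\ep\to|z|^{-2\beta}$ in energy and $\ep^{-2\beta}\Theta_\ep\to\frac a4|z|^{-4\beta}$ uniformly, by (\ref{f}), (\ref{theta}) and (\ref{bounds}). So as $\ep\to0$, the quantity $\ep^{-2\beta}(\Phi_s-\Phi_0)$ tends to:
\[
\int_{X\setminus\{|z|\leq s\}}y^m\big(|\na G|^2+\tfrac a4R_{y,s}G^2\big)dv(\ov g_s)-\int_{\mathbb R^{n+1}_+\setminus\{|z|\leq s\}}y^m\big|\na|z|^{-2\beta}\big|^2dz .
\]
When we integrate by parts, the two terms on $\{|z|=s\}$ cancel. By covariance, this limit is therefore:
\[
\int\big(|\na\phi|^2+\tfrac a4R_{\rho,s}(1+\phi)^2\big)d\mu_s ,
\]
which tends to $\cE(\phi)<0$ as $s\to0$. Choosing first $s$ and then $\ep$ small makes (\ref{crit}) negative. This proves Theorem~\ref{main} under (S). \hfill$\square$

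\section{The case of a Ricci lower bound}\label{ric}

We now assume (R). For Theorem~\ref{main} we follow the distance function method of \cite{DJ}, \cite{LQS} and \cite{WZ}, which is also the origin of the next lemma. For Theorem~\ref{mass}, a Busemann function takes the place of the spinor.

\begin{lemma}\label{geo}
There are $y_0,C>0$ such that for $s\leq y_0$ the following holds. If a $g_+$-geodesic starts at height $y<s$ and reaches height $s$, its initial angle with $\pa_y$ is at most $Cy/s$. A geodesic arc contained in $\{y\leq s\}$ has $\ov g$-length at most $Cs$.
\end{lemma}

\begin{proof}
Let $\omega$ be the angle with $\pa_y$ along a unit speed geodesic. Vertical geodesics are trivial. For the others, the Hessian of $\log y$ gives:
\[
\dot y=y\cos\omega,\qquad\dot\omega=(1+O(y))\sin\omega .
\]
So $y$ has at most one critical point, which is a maximum, and $\frac d{dt}\log\frac{\sin\omega}y=O(|\dot y|)$. Hence $\sin\omega/y$ varies by a bounded factor, which gives the first claim. On a monotone arc, let $(y_1,\omega_1)$ be the values at the highest point. The angle ranges in an interval of length at most $\frac\pi2\sin\omega_1$. Thus $\int y\,dt\leq\frac{Cy_1}{\sin\omega_1}\int d\omega\leq Cy_1$.
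\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} under {\rm(R)}]
Let $d$ be the distance to a point of $X$ and let $\varphi=e^{-d}/y$. By Lemma~\ref{geo}, $\log\varphi$ is Lipschitz on $\ov X$ and $\pa_y\varphi=O(y)$. Put $\tilde U=y^{-\beta}f(2\cosh d)$. Since $f$ decreases, the Laplacian comparison theorem gives $L(y^\beta\tilde U)\leq0$ in the sense of distributions. By (\ref{f}), $\tilde U\in H^1$, and as $y\to0$:
\[
\tilde U\to\varphi^\beta,\qquad-y^m\pa_y\tilde U\to\sigma\varphi^{n-\beta}.
\]
Testing with $(1-\chi(y/s))\tilde U$ and letting $s\to0$, we get $E(\tilde U)\leq\sigma P$, where $P=\int_M\varphi^n=\int_M\tilde U^p$. Now $P=\lim_{t\to\infty}ne^{-nt}\mathrm{Vol}\{d<t\}$. By the Bishop--Gromov theorem, $P<P_0$ unless $X=\HH$. So $\Lambda_\gamma(X)\leq\sigma P^{1-2/p}<\Lambda_\gamma(\HH)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mass} under {\rm(R)}]
Let $o_\ep=(0,\ep)$. The vertical geodesic ending at $q$ is a ray. Its Busemann function:
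\[
b=\lim_{\ep\to0}\big(\log\tfrac1\ep-d(\cdot,o_\ep)\big)
\]
satisfies $|\na b|=1$ almost everywhere and $\Delta_{g_+}b\geq-n$. So $L(e^{\beta b})=-\beta e^{\beta b}(\Delta_{g_+}b+n)\leq0$. Put $G_b=y^{-\beta}e^{\beta b}$ and $\zeta=G_b-G_0$.

We first show that $\zeta\to0$ at $q$. Let $z$ be small and $\ep\leq|z|$. Using the hyperbolic geodesic as a competitor, we get $d(z,o_\ep)\leq d_{\mathbb H}(z,o_\ep)+C|z|^n$. A path from $z$ to $o_\ep$ which reaches height $s\leq y_0$ has length at least $\log\frac{s^2}{y\ep}$. So a minimizing geodesic stays below height $C|z|$. By Lemma~\ref{geo} it stays in the chart and satisfies $\int y^ndt\leq C|z|^n$. Hence $|d-d_{\mathbb H}|(z,o_\ep)\leq C|z|^n$. It follows that $b=\log\frac y{|z|^2}+O(|z|^n)$ and $\zeta=O(|z|^{2\gamma})$.

Next, fix a compact subset of $Y$. By Lemma~\ref{geo}, the geodesics from its points to $o_\ep$ reach a height which is independent of small $\ep$. So $G_b$ is Lipschitz on this set and $\pa_yG_b=O(y)$. Since $m>-1$, cutting off near $M$ produces no boundary term. Thus for $\xi$ Lipschitz with compact support in $Y$:
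\[
E(\zeta,\xi)=-\int y^mF\xi-\int\xi\,d\varpi,\qquad d\varpi:=\beta y^\beta e^{\beta b}(\Delta_{g_+}b+n)\,dv(g_+)\geq0 .
\]
Taking $\xi=(1-\chi_s)G_0$ and using (\ref{green}), we obtain $\int G_0\,d\varpi=-\int y^mF(G_0+\zeta)<\infty$. Taking $\xi=(1-\chi_s)^2\zeta$ and using $\int y^m|\na\chi_s|^2=O(s^{2\beta})$, we obtain $E((1-\chi_s)\zeta)\to-\int y^mF\zeta-\int\zeta\,d\varpi$. So $\cJ((1-\chi_s)\zeta)\to-\int G_b\,d\varpi$. By Proposition~\ref{var}:
\[
c_0A\geq\beta\int_Xe^{2\beta b}(\Delta_{g_+}b+n)\,dv(g_+)\geq0 .
\]
If $A=0$, then $\Delta_{g_+}b=-n$ and $b$ is smooth. Bochner's formula gives $|\na^2b|^2\leq n$. Since $\na^2b$ has trace $-n$ and annihilates $\na b$, it equals $db\otimes db-g_+$. Lemma~\ref{rigid} concludes the proof.
\end{proof}

\section{The case of orders $\gamma>\frac12$}\label{ex}

We finally prove Theorem~\ref{sharp}. For small $\ep>0$, let $\rho$ solve $\rho'=(1+\rho^2-\ep\rho^{n+1})^{1/2}$ with $\rho(0)=0$, up to the first point $\ell$ where $\rho'=0$. The manifold $X$ is the double along $\{s=\ell\}$ of:
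\[
\big((0,\ell]\times\mathbb S^n,\ \rho^{-2}(ds^2+g_{\mathbb S^n})\big).
\]
It has $\cS=0$ by (\ref{VS}), and all its boundary points are flat. The hyperbolic space corresponds to $\rho_0=\sinh s$ on $(0,\infty)$. Below, $c$ and $C$ are positive constants depending only on $n$ and $\gamma$. The equation for $\rho$ gives:
\begin{equation}\label{rho}
\rho\leq\rho_0,\qquad\rho^{-2}-\rho_0^{-2}\geq c\ep\ \text{ on }[1,2],\qquad e^{-(n-1)\ell}\leq\rho(\ell)^{1-n}\leq\ep .
\end{equation}

Put $\varkappa=\gamma^2-\frac14>0$. Then $L$ is the conformal Laplacian of $g_+$ plus $\varkappa$, so the spectral assumption holds. We take for $h_0$ the round metric on both components. For $\tilde U$ smooth, the function $v=\rho^{-(n-1)/2}y^\beta\tilde U$ satisfies:
\[
E(\tilde U)=\lim_{t\to0}\Big[\int_{s>t}\Big(|\na v|^2+\frac{(n-1)^2}4v^2+\frac\varkappa{\rho^2}v^2\Big)+\frac m{2t}\int_{s=t}v^2\Big],
\]
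where the integrals are taken in the product metric.

We decompose $v$ in spherical harmonics. Fix one of degree $j$ and put $\kappa=j+\frac{n-1}2$. Let $v_1,v_2$ be its coefficients on the two halves, and let $f_1,f_2$ be the coefficients of the two traces of $\tilde U$. Let $\varphi$ be the solution of $\varphi''=(\kappa^2+\varkappa\rho_0^{-2})\varphi$ which decays at infinity and is asymptotic to $s^{m/2}$ at $0$. Denote its energy on $\HH$ by $\lambda_j$, and put $\nu_j=\int_1^2\varphi^2$. Coercivity on $\HH$ gives $\nu_j\leq C\lambda_j$. Riccati comparison gives $\kappa\leq-\varphi'/\varphi\leq(\kappa^2+\varkappa\rho_0^{-2})^{1/2}$. So, uniformly in $j$:
\[
-\frac{\varphi'(\ell)}{\varphi(\ell)}=\kappa+\eta,\qquad0\leq\eta\leq Ce^{-2\ell},\qquad\kappa\varphi(\ell)^2\leq C\ep\nu_j .
\]

Write $v_i=f_i\varphi+Z_i$, $\alpha_i=f_i\varphi(\ell)$ and $b=v_1(\ell)=v_2(\ell)$. After an integration by parts, the energy of the $i$-th half is:
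\begin{multline*}
E_i=\lambda_jf_i^2-(\kappa+\eta)(2\alpha_ib-\alpha_i^2)+\int_0^\ell\big(Z_i'^2+\kappa^2Z_i^2\big)\\
+\varkappa\int_0^\ell\big(\rho_0^{-2}Z_i^2+(\rho^{-2}-\rho_0^{-2})v_i^2\big).
\end{multline*}
As $Z_i(0)=0$, the first integral is at least $\kappa(b-\alpha_i)^2$. By (\ref{rho}), the last term is at least $c\ep\nu_jf_i^2$. Minimizing in $b$ gives:
\[
\sum_{i=1,2}\Big[\kappa(b-\alpha_i)^2-(\kappa+\eta)(2\alpha_ib-\alpha_i^2)\Big]\geq-2\eta(\alpha_1^2+\alpha_2^2)-16\kappa|\alpha_1\alpha_2| .
\]
For $\ep$ small, independently of $j$, we deduce:
\begin{align}
E_1+E_2&\geq\lambda_j(f_1^2+f_2^2)+\ep\nu_j\big(c(f_1^2+f_2^2)-C|f_1f_2|\big)\nonumber\\
&\geq\big(\lambda_j+\tfrac c2\ep\nu_j\big)f_1^2+\tfrac2p\lambda_jf_2^2 .\label{mode}
\end{align}
The last step uses Young's inequality, $\nu_j\leq C\lambda_j$ and $\frac2p<1$.

The sum of (\ref{mode}) over all harmonics extends by density to $\tilde U\in H^1$. Label the components of $M$ so that the $L^p$-norms of the traces satisfy $N_1\geq N_2$. If $N_1>0$, the sharp inequality on $\HH$ gives:
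\[
E(\tilde U)>\Lambda_\gamma(\HH)\big(N_1^2+\tfrac2pN_2^2\big)\geq\Lambda_\gamma(\HH)\big(N_1^p+N_2^p\big)^{2/p}.
\]
With (\ref{large}), this proves the equality and shows that there is no minimizer.

By (\ref{mode}) again, the Green operator of $X$, restricted to one boundary sphere, has eigenvalues at most $(\lambda_j+\frac c2\ep\nu_j)^{-1}<\lambda_j^{-1}$. So the Green kernel of $\HH$ minus that of $X$ is a continuous zonal kernel with positive eigenvalues. Its value on the diagonal is therefore positive. This value is a positive multiple of $-A$, and so $A<0$. \hfill$\square$

\end{document}
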